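\documentclass[a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,hyperref}
\usepackage[textwidth=400pt,textheight=640pt,centering]{geometry}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Li}{\mathcal{L}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\w}{\omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\e}{\mathrm{e}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dd}{\mathrm{d}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ran}{ran}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{Slowly Varying Hamiltonians Stay Gapped:\\
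A Spatial Adiabatic Theorem for Interacting Lattice Systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a lattice Hamiltonian whose couplings vary slowly in space has a
gapped ground state, provided the Hamiltonians with frozen couplings satisfy a
condition of local topological order with a uniform local gap. The result holds
for spins and fermions on $\Z^d$, at any interaction strength, and allows
anyons. The admissible gradient is independent of the total variation of the
couplings, which may be infinite. The theorem therefore covers changes that are
not small in any interaction norm, such as skyrmion lattices and shifts of an
incommensurate frequency. In particular, charge-conserving topological phases
in this class survive a weak uniform magnetic field of arbitrary flux. The
ground state is defined by parallel transport and its gap is verified
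afterwards. Each site has its own transport, whose generator grows linearly
with the distance from that site.
\end{abstract}

\section{Introduction}

An insulator whose couplings change slowly in space is usually described by
freezing them. Near each point one expects to see the ground state that belongs
to the local value of the couplings, and one expects the gap to stay open. In
formulas, if $H(z)=\sum_y h_y(z)$ is gapped for every value of a parameter $z$,
then
\[
H[f]:=\sum_{y\in\Z^d}h_y(f(y))
\]
should be gapped whenever $f$ has a small gradient. This spatial adiabatic
principle is used in the classification of defects and textures \cite{TK} and
in the theory of higher Berry classes \cite{KSp}. It also contains the stability
of an insulator in a weak magnetic field: there $z$ is a constant vector
potential and $f$ is linear. For strongly interacting systems the principle
has, to our knowledge, not been proved.

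We prove it under a local topological order condition of the kind used in the
general stability theorems for small perturbations. There is an $\eps_0>0$ such
that, for \emph{every} $f$ with Lipschitz constant $\eps\le\eps_0$, the
Hamiltonian $H[f]$ has a locally unique gapped ground state. The bound on the
gap does not depend on $f$, and near each site $x$ the state agrees with the
frozen ground state at $f(x)$ up to an error of order $\eps$.

The main difficulty is that $H[f]$ is not a small perturbation of any frozen
Hamiltonian. If $f$ is bounded, one can try to undo the variation with a
spatially modulated quasi-adiabatic flow. The threshold obtained in this way
shrinks as the range of $f$ grows, so it is useless for linear $f$. The
obstruction is real. A magnetic field changes the charge density of a Hall
insulator, which no bounded charge-conserving flow can do
\cite[Remark~2.4]{MMMTW}.

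For a single particle the question is well understood. Avron and Simon
\cite{AS} and Nenciu \cite{Ne86} proved that gaps persist under changes of the
magnetic field, and Bellissard \cite{Be} proved Lipschitz continuity of the gap
edges for Hofstadter-like spectra. For many-body systems, gap stability is known
for perturbations that are uniformly small. The reference systems include
commuting projector models \cite{BHM}, frustration-free models with local
topological quantum order (LTQO) \cite{MZ,NSY}, and free fermions
\cite{Ha,DS}. Large perturbations have been treated when they act far from the
observable \cite{BDDF,CMS}; the conclusion is then local and does not include a
gap. Kubota's homotopy theory of invertible spin systems \cite{Ku} points out
that continuity of the gap is unclear in general.

The closest earlier result is due to Marcelli, Miyao, Monaco, Teufel and Wesle
\cite{MMMTW}. They show that the gapped regions of the Hofstadter butterfly
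persist under weak interactions, at rational and irrational flux. (See
\cite{CGMT} for weak interactions in the Hartree--Fock approximation.) In their
proof the dependence on the field is controlled by one-body perturbation
theory, which has no counterpart for a strongly interacting or topologically
ordered system.

We take the central idea of our proof from \cite{MMMTW}. One defines the
candidate state by parallel transport, proves a gap for approximating systems
with uniform constants, and passes the gap inequality to the limit. Our
approximants are bounded functions $f$, and the constants have to be uniform in
the bound. To achieve this we connect $f$ to the constant $f(x)$, separately for
each site $x$. This is a many-body version of the recentring of the gauge in
magnetic perturbation theory \cite{Ne02}. The generator of the resulting
transport has size $\eps|y-x|$ at the site $y$. Generators with such growth were
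proposed in \cite[Remark~2.4]{MMMTW} and studied in \cite{TWW}.

The new step is a comparison of the transports based at different sites. An
excitation at distance $r$ from $x$, seen through the transport based at $x$, is
spread over a distance of order $\eps r$. It can therefore be counted by the
transport based at its own position, at a much smaller scale. Iterating this
observation bounds all excitations by the energy. That bound reduces the gap to
a statement at one fixed scale, in the spirit of Knabe's criterion \cite{Kn}.

Two comments delimit the result.
\begin{itemize}
\item A gap of the frozen systems is not enough (Remark~\ref{rem:ising}). Our
hypothesis requires a uniform local gap in the bulk. It allows gapless edge
modes, but we do not cover all models with polynomially small local gaps that
are treated in \cite{MZ,NSY}.
\item We work on the infinite lattice and make no claim about tori. Our lower
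bound on the gap is explicit but not optimal.
\end{itemize}

\paragraph{Structure of the paper.}
Section~\ref{sec:results} introduces the models and states the two main
results. Theorem~\ref{thm:main}, on slowly varying couplings, is proved in
Section~\ref{sec:main}. Theorem~\ref{thm:mag}, on magnetic fields, is proved in
Section~\ref{sec:mag}. Appendix~\ref{app:basic} recalls standard facts on
dynamics and parallel transport. Appendix~\ref{app:tools} contains the
propagation bounds and verifies our hypothesis for two classes of examples.

\section{Model and results}\label{sec:results}

\subsection{Slowly varying Hamiltonians}

Let $\A$ be the quasi-local algebra of spins or fermions on $\Z^d$, with
finitely many states per site. We write $\A_X$ for the subalgebra of a region
$X$, $\A_0$ for the local algebra, $|x|$ for the maximum norm, and $B(x,r)$ for
the closed ball. For fermions, all states, all Hamiltonian terms, and all
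operators that occur in operator inequalities are even.

A \emph{profile} is a function $F(u)=C\e^{-u^a}$ with $C>0$ and $0<a\le1$. An
operator $O$ is \emph{$F$-localized in $B(x,\rho)$} if
\[
\|O\|\le F(0)\qquad\text{and}\qquad
\dist\bigl(O,\A_{B(x,\rho+u)}\bigr)\le F(u)\quad\text{for all }u\ge0 .
\]
For $\rho=0$ we say \emph{at $x$}. A \emph{Hamiltonian with profile $F$} is a
family $H=(h_y)_{y\in\Z^d}$ of self-adjoint operators with $h_y$ being
$F$-localized at $y$. Its derivation is $\Li_HA=\sum_y[h_y,A]$, and we write
$H\simeq H'$ if $\Li_H=\Li_{H'}$. A state $\w$ is a \emph{locally unique gapped
ground state} of $H$ with gap $\gamma$ if
\begin{equation}\label{eq:gap}
\w(A^*\Li_HA)\ge\gamma\bigl(\w(A^*A)-|\w(A)|^2\bigr)
\qquad\text{for all }A\in\A_0 .
\end{equation}
We abbreviate this to ``ground state with gap $\gamma$''.

\begin{definition}\label{def:adm}
A family of Hamiltonians $H(z)=(h_y(z))$ and pure states $\w_z$, $z\in\R^k$, is
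\emph{admissible} if there are Hamiltonians $P(z)=(p_y(z))$, a profile $F_0$
and a constant $C_0\ge1$ with the following properties.
\begin{enumerate}
\item[(A1)] The maps $z\mapsto h_y(z)$ and $z\mapsto p_y(z)$ are $C^1$. Their
values and first partial derivatives are $F_0$-localized at $y$.
\item[(A2)] $H(z)\simeq P(z)$, $\ p_y(z)\ge0$, and $\w_z(p_y(z))=0$.
\item[(A3)] For all $z$, $x$, $r\ge0$ and all $O\in\A_{B(x,r)}$ with
$0\le O\le1$,
\[
O\le C_0\bigl(\w_z(O)+N_{x,r}(z)\bigr)+F_0(r),
\qquad N_{x,r}(z):=\sum_{y\in B(x,2r)}p_y(z).
\]
\end{enumerate}
\end{definition}

Condition (A3) says that an event which is rare in the ground state can be
likely only at an energy cost nearby. No translation invariance is assumed, and
the terms $h_y(z)$ may be frustrated. Appendix~\ref{app:ex} verifies (A2) and
(A3) for two classes.
\begin{itemize}
\item Frustration-free models with LTQO and a uniform local gap. These include
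the commuting projector models of \cite{BHM}, for example the toric code. For
quantum double and string-net models see the references in \cite{NSY}.
\item Gapped free fermions, including Chern insulators.
\end{itemize}

For $f:\Z^d\to\R^k$ we set $H[f]:=(h_y(f(y)))_y$, and we define $P[f]$ in the
same way. We call $f$ \emph{$\eps$-Lipschitz} if $|f(y)-f(y')|\le\eps|y-y'|$,
with the Euclidean norm on $\R^k$.

\subsection{Main results}

\begin{theorem}\label{thm:main}
Let $(H(z),\w_z)_{z\in\R^k}$ be admissible and put $\gamma:=1/(12C_0)$. There
is $\eps_0>0$, depending only on $d,k,C_0,F_0$, with the following property.
For every $\eps\le\eps_0$, every $\eps$-Lipschitz function $f$ and every
Hamiltonian $V$ with profile $\eps F_0$ there is a state $\w_{f,V}$ such that:
\begin{enumerate}
\item[(i)] $\w_{f,V}$ is a locally unique gapped ground state of $H[f]+V$ with
gap $\gamma$.
\item[(ii)] For each $x\in\Z^d$ there is an automorphism $\beta_x$ of $\A$ with
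\[
\w_{f,V}=\w_{f(x)}\circ\beta_x .
\]
If $O$ is $F$-localized in $B(x,\rho)$, then $\beta_x^{\pm1}(O)$ is
$F'$-localized in $B(x,4\rho)$. If $\rho=0$, then also
$\|\beta_x(O)-O\|\le C\eps$. Here $F'$ and $C$ depend only on $F,d,k,C_0,F_0$.
\item[(iii)] The map $(f,V)\mapsto\w_{f,V}$ is continuous from site-wise
convergence to the weak$^*$ topology.
\end{enumerate}
\end{theorem}

\noindent Section~\ref{sec:main} contains the proof. The function $f$ need not
be bounded, and this gives two immediate applications.
\begin{itemize}
\item Suppose the couplings take values in a compact manifold $M$, and let
$\theta:\R^d\to M$ be a $C^1$ map with bounded gradient, such as a skyrmion
lattice. If $z\mapsto H(\theta(z))$ is admissible, the choice $f(y)=\eps y$
gives a gap for the dilated texture.
\item Suppose the quasi-periodic family $\sum_yh_y(z+\nu\cdot y)$, $z\in\R$, is
admissible. The choice $f(y)=(\nu'-\nu)\cdot y$ gives a gap for all frequencies
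$\nu'$ near $\nu$, rational or not.
\end{itemize}

The second theorem concerns magnetic fields. Let $q_w\in\A_{\{w\}}$ be
self-adjoint charges with $\sup_w\|q_w\|<\infty$. An operator $O$
\emph{conserves charge} if $\sum_w[q_w,O]=0$. A uniform field is a real
antisymmetric $d\times d$ matrix $b$, with vector potential
$\mathbf a(y)=\frac12by$. The Peierls substitution of a charge-conserving
Hamiltonian $H$ is $H^b=(h^b_y)$, where
\begin{equation}\label{eq:peierls}
h_y^b:=\e^{\ii\sum_w\chi_y(w)q_w}\,h_y\,\e^{-\ii\sum_w\chi_y(w)q_w},
\qquad
\chi_y(w):=\int_y^w\mathbf a\cdot\dd l=\mathbf a(y)\cdot(w-y).
\end{equation}
The integral is taken along the straight line.

\begin{theorem}\label{thm:mag}
Let $(H,\w)$ be admissible as a constant family, with charge-conserving $h_y$
and $p_y$, and let $V$ be a charge-conserving Hamiltonian. There are
$b_0,\lambda_0>0$ such that, for $\|b\|\le b_0$ and $|\lambda|\le\lambda_0$, the
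Hamiltonian $(H+\lambda V)^b$ has a locally unique gapped ground state
$\w_{b,\lambda}$ with gap $1/(12C_0)$. This state is weak$^*$ continuous in
$(b,\lambda)$ and equals $\w$ at $(0,0)$. It has the form $\w\circ\beta_0$, with
$\beta_0$ as in Theorem~\ref{thm:main}(ii).
\end{theorem}

\noindent Section~\ref{sec:mag} contains the proof. In the terminology of
\cite{MMMTW}, every such phase extends to a uniformly gapped region in the
field. For weakly interacting Hofstadter-like models this is the result of
\cite{MMMTW}. The strongly interacting and topologically ordered cases are new.

\begin{remark}\label{rem:ising}
Condition (A3) cannot be replaced by a gap. Let $d=1$, let $\sigma_y$ be the
third Pauli matrix, and put
$h_y(z)=-\sigma_y\sigma_{y+1}+2\sin z\,(\sigma_y-\sigma_{y+1})$. Every frozen
Hamiltonian generates the Ising dynamics. The all-up state is gapped and
satisfies (A1) and (A2). For $f(y)=\eps y$, however, $H[f]$ contains the field
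$2\sum_y(\sin\eps y-\sin\eps(y-1))\sigma_y$. Flip the spins on a half period
where the sine increases. In a state that is everywhere close to all-up, this
costs at most $4$ and gains almost $8$. No such state is a ground state.
\end{remark}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

We use the filter $O\mapsto\widetilde O$ and the parallel transport of
Appendix~\ref{app:basic}, always with $\gamma=1/(12C_0)$. An \emph{annihilator}
of a state $\w$ is a self-adjoint $Z$ with $\w(Z^2)=0$. We write $\Omega$ and
$K$ for the GNS vector and Hamiltonian, and omit the representation from the
notation.

Constants $C$ and profiles $F$ may change from line to line. They depend only on
$d,k,C_0,F_0$ and on the profiles of the operators under consideration. They
never depend on $f$, $\eps$, $z$ or on lattice sites. Note that $F(cu)$,
$\sqrt{F(u)}$ and $(1+u)^mF(u)$ are again bounded by profiles.

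The proof has three parts.
\begin{enumerate}
\item In Section~\ref{sec:frozen} we bound annihilators of a frozen state by the
local energy. In Section~\ref{sec:small} we recall why such a bound implies
stability under small perturbations.
\item In Section~\ref{sec:bounded} we treat bounded $f$. Assuming a gap
$\gamma$ whenever $\|f\|_\infty\le R$, we prove the same kind of bound and a gap
$2\gamma$, uniformly in $R$. This allows us to increase $R$ by a fixed amount.
\item In Section~\ref{sec:all} we pass to the limit $R\to\infty$.
\end{enumerate}

\subsection{The frozen systems}\label{sec:frozen}

An additive error cannot be summed over an infinite lattice. The next lemma
replaces it by a small annihilator.

\begin{lemma}\label{lem:sharp}
Let $Z$ be an annihilator of $\w$ with $Z\le\delta$, where $\delta>0$. There is
an annihilator $Z^\sharp$ of $\w$ with
\[
Z\le Z^\sharp,\qquad\|Z^\sharp\|\le2\delta,\qquad
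\dist(Z^\sharp,\A_X)\le2\dist(Z,\A_X)\quad\text{for all }X .
\]
\end{lemma}

\begin{proof}
Put $Z^\sharp=\delta\,g(Z/\delta)$, where
\[
g(t)=\frac{t+t^2}{1+t^2}=1+\operatorname{Re}\frac{1+\ii}{t-\ii}.
\]
Then $g(0)=0$, $|g|\le2$, and $g(t)-t=t^2(1-t)/(1+t^2)\ge0$ for $t\le1$. By the
resolvent identity, $Z\mapsto\delta g(Z/\delta)$ is $\sqrt2$-Lipschitz on
self-adjoint operators. Apply this to self-adjoint approximants of $Z$ in
$\A_X$.
\end{proof}

\begin{lemma}\label{lem:frozen}
Fix $z$ and write $\w=\w_z$, $p_y=p_y(z)$, $N_{x,r}=N_{x,r}(z)$.
\begin{enumerate}
\item[(a)] $\w$ is a ground state of $P(z)$ with gap $1/C_0$. It is the only
state that vanishes on all $p_y$.
\item[(b)] If an annihilator $Z$ of $\w$ is $F$-localized in $B(x,\rho)$, then
\[
\pm Z\le C\sum_{|w|\le4\rho}p_{x+w}+\sum_wF(|w|)\,p_{x+w},
\]
with $C$ and $F$ independent of $\rho$.
\item[(c)] If an annihilator $Z$ of $\w$ is $F$-localized at $x$, then for all
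$r\ge0$
\[
Z^2\le C_0\,ZN_{x,r}Z+F(r).
\]
\item[(d)] There is $m_0>0$, independent of $z$, such that every ground state
$\w'$ of $P(z)$ with gap $\gamma$ and $\sup_y\w'(p_y)\le m_0$ equals $\w$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By (A2), $K=\sum_yp_y$ as a form on $\A_0\Omega$. Letting $r\to\infty$ in
(A3) gives $O\le C_0(\w(O)+K)$ for all local $0\le O\le1$. Since $\w$ is pure,
Kaplansky's theorem lets $O$ tend strongly to
$1-|\Omega\rangle\langle\Omega|$. This proves the gap. A state that vanishes on
all $p_y$ is bounded by $C_0\w$, again by (A3), and so equals $\w$.

(b) Let $Y$ be an annihilator and $\theta=\dist(Y,\A_{B(x,r)})$. Choose a
self-adjoint $Y'\in\A_{B(x,r)}$ with $\|Y-Y'\|=\theta$. Then
$Y\le|Y'|+\theta$, $\|Y'\|\le2\|Y\|$ and $\w(|Y'|)\le\w(Y'^2)^{1/2}\le\theta$.
Applying (A3) to a multiple of $|Y'|$ gives
\begin{equation}\label{eq:add}
Y-2C_0\|Y\|N_{x,r}\le(C_0+1)\theta+2\|Y\|F_0(r).
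\end{equation}
The left side is an annihilator, and it is also bounded above by $\|Y\|$.

Put $r_n=4^n\max\{2\rho,1\}$ and $Z_0=Z$, and define
\[
Z_{n+1}:=\bigl(Z_n-2C_0\|Z_n\|N_{x,r_n}\bigr)^\sharp .
\]
Here we use Lemma~\ref{lem:sharp} with the smaller of the two upper bounds just
obtained. (If $Z_n=0$, put $Z_{n+1}=0$.) Thus $\|Z_n\|\le2^n\|Z\|$.

Let $\theta_n(r)=\dist(Z_n,\A_{B(x,r)})$. For $r\ge r_{n+1}$, the operator
$N_{x,r_n}$ has at most $(r+1)^d$ terms, each within $F_0(r/2)$ of
$\A_{B(x,r)}$. So there is one profile $F$ such that
\[
\theta_0(r)\le F(r)\quad(r\ge r_0),\qquad
\theta_{n+1}(r)\le2\theta_n(r)+2^nF(r)\quad(r\ge r_{n+1}).
\]
Hence $\theta_n(r_n)\le4^nF(r_n)$. Since $4^n\le r_n$, \eqref{eq:add} now gives
$\|Z_{n+1}\|\le F(r_n)$ with a new profile. In particular $Z_n\to0$, and
\[
Z\le2C_0\sum_{n\ge0}\|Z_n\|N_{x,r_n}.
\]
The term $n=0$ involves only sites with $|w|\le\max\{4\rho,2\}$. The other
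terms give $p_{x+w}$ a total coefficient of at most $F(|w|)$. The same argument
applies to $-Z$.

(c) Choose a self-adjoint $Z'\in\A_{B(x,r)}$ with $\|Z-Z'\|\le\theta:=F(r)$.
Let $O$ be its spectral projection for $\{|t|>\sqrt\theta\}$. Then
$\w(O)\le\w(Z'^2)/\theta\le\theta$ and $\|(1-O)Z\|\le\sqrt\theta+\theta$.
Insert (A3) in $Z^2=ZOZ+Z(1-O)Z$.

(d) Put $m=\sup_y\w'(p_y)$. Let $Z=\widetilde p_x$ be filtered with the dynamics
of $P(z)$. It annihilates $\w$, and $Z\Omega'=\w'(p_x)\Omega'$ by
\eqref{eq:eig}. Evaluating (c) in $\w'$ gives
\[
\w'(p_x)^2\le C_0(4r+1)^dm\,\w'(p_x)^2+F(r).
\]
If $0<m\le1/(2C_0)$, choose $r$ with $C_0(4r+1)^dm=\frac12$. Then
$m^2\le2F(r)$. This is impossible for small $m>0$, because $r$ grows like
$m^{-1/d}$. So $m=0$, and (a) applies.
\end{proof}

\subsection{Small perturbations}\label{sec:small}

Call a pair $(H,\w)$ \emph{stable} if $\w$ is a ground state of $H$ with gap
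$2\gamma$ and the following holds. For every profile $F$ there is $C(F)$ such
that
\begin{equation}\label{eq:stable}
\sum_y|\langle\xi,Z_y\xi\rangle|\le C(F)\,\langle\xi,K\xi\rangle,
\qquad\xi\in D(K^{1/2}),
\end{equation}
whenever each $Z_y$ is an annihilator of $\w$ that is $F$-localized at $y$.

The next statement is the argument of Bravyi, Hastings and Michalakis
\cite{BHM}, in the infinite-volume form of \cite{NSY}. We include the proof
because we need its uniformity and its independence of the path.

\begin{proposition}\label{prop:small}
Let $(H,\w)$ be stable, let $H$ have profile $F_1$, and let $F_2$ be a profile.
There is $\eta>0$, depending only on $d,\gamma,F_1,F_2$ and the function
$C(\cdot)$, with the following property. Each $H+V$ with $V$ of profile
$\eta F_2$ has a ground state $\w_V$ with gap $\gamma$, and $\w_0=\w$. If
$\alpha$ is the transport along a $C^1$ path $H+V(s)$ of such Hamiltonians, then
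$\w_{V(1)}=\w_{V(0)}\circ\alpha$.
\end{proposition}

\begin{proof}
For finite $\Lambda$ put $V^\Lambda=\sum_{y\in\Lambda}V_y$ and
$K_s=K+sV^\Lambda$. Let $[0,s_*]\subseteq[0,1]$ be the largest interval on
which the bottom $E_s$ of the spectrum of $K_s$ is a simple eigenvalue with gap
at least $\gamma$. The transport along $H+sV^\Lambda$ is implemented by
unitaries $U_s\in\A$. For $s\le s_*$, the vector $U_s\Omega$ is the ground state
of $K_s$. By \eqref{eq:W},
\[
U_s^*K_sU_s=K+\sum_{y\in\Lambda}\int_0^sU_t^*\,\widetilde V_y\,U_t\,\dd t ,
\]
where the filter under the integral refers to $H+tV^\Lambda$.

Each summand is $\eta F$-localized at $y$. By \eqref{eq:eig} it has $\Omega$ as
an eigenvector, so subtracting the eigenvalue leaves an annihilator. Then
\eqref{eq:stable} gives $U_s^*K_sU_s-E_s\ge(1-C\eta)K$. For small $\eta$ the gap
of $K_s$ is therefore at least $3\gamma/2$ on $[0,s_*]$. Norm continuity in $s$
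forces $s_*=1$.

Let $\w_V^\Lambda$ be the state given by the lowest eigenvector of
$K+V^\Lambda$. For any path as in the statement we now have
$\w^\Lambda_{V(1)}=\w^\Lambda_{V(0)}\circ\alpha^\Lambda$, where
$\alpha^\Lambda$ is the transport along $H+V(s)^\Lambda$. Moreover
$\alpha^\Lambda\to\alpha$ as $\Lambda\uparrow\Z^d$. The straight path from $0$
to $V$ shows that $\w^\Lambda_V$ has a limit $\w_V$. Both the identity for
general paths and the inequality \eqref{eq:gap} pass to the limit.
\end{proof}

\subsection{Bounded functions}\label{sec:bounded}

Let $\cF_R$ be the convex set of $\eps$-Lipschitz functions with
$\|f\|_\infty\le R$. For $f_0,f_1\in\cF_R$, let $\alpha_{f_0,f_1}$ be the
transport along $s\mapsto P[(1-s)f_0+sf_1]$. By (A1), its generator at $y$ is
$|f_1(y)-f_0(y)|F$-localized at $y$. We identify $z\in\R^k$ with the constant
function.

We say that $\mathrm I(R)$ holds if there are states $(\w_f)_{f\in\cF_R}$ such
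that
\begin{enumerate}
\item[(I1)] $\w_f$ is a ground state of $P[f]$ with gap $\gamma$;
\item[(I2)] $\w_{f_1}=\w_{f_0}\circ\alpha_{f_0,f_1}$ for all $f_0,f_1\in\cF_R$;
\item[(I3)] for constant $f=z$, the state $\w_f$ is the given state $\w_z$.
\end{enumerate}

\begin{proposition}\label{prop:key}
Let $\eps$ be sufficiently small, independently of $R$. If $\mathrm I(R)$
holds, then $(P[f],\w_f)$ is stable for all $f\in\cF_R$, with $C(\cdot)$
independent of $f$, $R$ and $\eps$.
\end{proposition}

\begin{proof}
Fix $f$ and write $\w=\w_f$. For each site $x$ put
\[
\alpha_x:=\alpha_{f(x),f},\qquad
p^x_y:=\alpha_x^{-1}\bigl(p_y(f(x))\bigr),\qquad n_y:=p^y_y .
\]
By (I2) and (I3), $\w=\w_{f(x)}\circ\alpha_x$. So all $p^x_y$ are positive
annihilators of $\w$. The generator of $\alpha_x$ at $y$ has size $\eps|y-x|$,
and Lemma~\ref{lem:growth} applies. Together with (A1) it gives
\begin{align}
&p^x_y\text{ is $F$-localized in }B(y,|x-y|/50),\label{eq:far}\\
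&p^x_y-p_y(f(y))\text{ is $\eps C_rF$-localized at $y$, if }|x-y|\le r .
\label{eq:near}
\end{align}

\emph{Step 1: counting excitations.}
Fix $\xi=A\Omega$ with $A\in\A_0$, and put
\[
S(v):=\sum_y\langle\xi,p^{y-v}_y\xi\rangle,\qquad
N(\xi):=S(0)=\sum_y\langle\xi,n_y\xi\rangle .
\]
Each term of $S(v)$ equals $\w(A^*[p^{y-v}_y,A])$. So \eqref{eq:far} gives
$S(v)\le C_A(1+|v|)^d$, and
\[
\sigma:=\sup_v\frac{S(v)}{\Phi(|v|)}<\infty,\qquad\text{where}\quad
\Phi(r):=\exp\bigl(\log^3(\e+r)\bigr).
\]

Let $Z_y$ be annihilators of $\w$ that are $F$-localized in $B(y,\rho)$. Then
$\alpha_y(Z_y)$ is an annihilator of $\w_{f(y)}$, and it is $F$-localized in
$B(y,2\rho)$ by Lemma~\ref{lem:growth}(a). Apply Lemma~\ref{lem:frozen}(b),
transform back with $\alpha_y^{-1}$, and sum over $y$. The result is
\begin{equation}\label{eq:rec}
\sum_y|\langle\xi,Z_y\xi\rangle|
\le C\sum_{|w|\le8\rho}S(w)+\sum_wF(|w|)S(w)\le C\,\Psi(\rho)\,\sigma ,
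\end{equation}
with $\Psi(\rho):=(1+\rho)^d\Phi(8\rho)$.

Now take $Z_y=p^{y-v}_y$. By \eqref{eq:far} this gives
$S(v)\le C\Psi(|v|/50)\sigma$. Since $\Psi(r/50)/\Phi(r)\to0$ as $r\to\infty$,
there is a constant $\ell$ with $S(v)\le\frac12\Phi(|v|)\sigma$ for $|v|>\ell$.
Hence
\[
\sigma\le\max_{|v|\le\ell}S(v).
\]
For $|v|\le\ell$, the differences $p^{y-v}_y-n_y$ are annihilators, and they are
$\eps F$-localized at $y$ by \eqref{eq:near}. So \eqref{eq:rec} gives
$S(v)\le S(0)+C\eps\sigma$. For small $\eps$ we conclude that
$\sigma\le2S(0)$. Therefore
\begin{equation}\label{eq:dom}
\sum_y|\langle\xi,Z_y\xi\rangle|\le C\,\Psi(\rho)\,N(\xi).
\end{equation}

\emph{Step 2: comparison with the energy.}
Let $\mathcal N=(n_y)$ and $D=P[f]-\mathcal N$. By \eqref{eq:near}, $D$ has
profile $\eps F$. In this step and the next, $\tau_t$ and the filter refer to
$P[f]$. By \eqref{eq:same} and \eqref{eq:W}, $P[f]$ generates the same
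derivation as the Hamiltonian with terms
\[
\widetilde n_y+\widetilde D_y
=n_y+\int W(t)\,\tau_t(\ii\Li_{\mathcal N}n_y)\,\dd t
+\int W(t)\,\tau_t(\ii\Li_Dn_y)\,\dd t+\widetilde D_y .
\]
The first integrals together generate the zero derivation. Indeed,
$\sum_{y,y'}[[n_{y'},n_y],O]$ converges absolutely for localized $O$ and
vanishes by antisymmetry. Thus $P[f]\simeq\mathcal N+(Z_y)_y$, where
\[
Z_y:=\widetilde D_y-\w(D_y)+\int W(t)\,\tau_t(\ii\Li_Dn_y)\,\dd t .
\]
Both $\Li_{P[f]}n_y$ and $\Li_{\mathcal N}n_y$ annihilate $\Omega$, hence so
does $\Li_Dn_y$. By (I1) and \eqref{eq:eig}, $Z_y$ is then an annihilator. It is
$\eps F$-localized at $y$. So \eqref{eq:dom} gives
$|\langle\xi,K\xi\rangle-N(\xi)|\le C\eps N(\xi)$, and for small $\eps$
\begin{equation}\label{eq:KN}
\tfrac12N(\xi)\le\langle\xi,K\xi\rangle\le2N(\xi).
\end{equation}

The space $\A_0\Omega$ is a core for $K$. By Fatou's lemma the bound $N\le2K$
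extends to $D(K^{1/2})$. The form $N$ is then continuous in the form norm of
$K$, so \eqref{eq:KN} and \eqref{eq:dom} extend as well. This proves
\eqref{eq:stable}.

\emph{Step 3: the gap.}
By (I1), $K$ has a simple kernel and no spectrum in $(0,\gamma)$. Suppose that
it has spectrum in $[\gamma,2\gamma)$. Choose a unit vector $\psi$ with spectral
support in a subinterval of $[\gamma,2\gamma]$ of length at most $\gamma/2$. Put
$A_x=\widetilde n_x$. This is an annihilator, $F$-localized at $x$. The support
properties of $\widehat w$ give
\[
\langle\psi,A_x\psi\rangle=\langle\psi,n_x\psi\rangle,\qquad
\langle A_x\psi,KA_x\psi\rangle\le3\gamma\|A_x\psi\|^2 .
\]
For a radius $r$ to be chosen, define the annihilator
\[
Y_x:=C_0A_x\Bigl(\sum_{y\in B(x,2r)}n_y\Bigr)A_x-\tfrac12A_x^2 .
\]
By \eqref{eq:KN} and $6\gamma C_0=\frac12$, we have
$\langle\psi,Y_x\psi\rangle\le0$.

On the other hand, apply Lemma~\ref{lem:frozen}(c) to $\alpha_x(A_x)$ and
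transform back. Then use \eqref{eq:near} to replace $p^x_y$ by $n_y$. This gives
a profile $F_1$ with
\[
Y_x\ge\tfrac12A_x^2-F_1(r)-C_r\eps .
\]
Put $\delta^2=2F_1(r)$. Take $r$ so large that $\delta\le1$, and then $\eps$ so
small that $C_r\eps\le F_1(r)$. The annihilator $Z_x:=A_x-Y_x/\delta$ satisfies
\[
Z_x\le A_x-\frac{A_x^2}{2\delta}+\delta\le2\delta,\qquad
\dist\bigl(Z_x,\A_{B(x,2r+u)}\bigr)\le C\delta^{-1}(1+r)^d\e^{-u^a},
\]
with $C$ and $a$ independent of $r$.

Let $Z_x^\sharp$ be given by Lemma~\ref{lem:sharp}, and put
$\rho=2r+r^{2/a}$. We have $(r^{2/a}+u)^a\ge\frac12(r^2+u^a)$, and
$\delta^{-2}(1+r)^d\e^{-r^2/2}$ is bounded in $r$. Hence $Z_x^\sharp/\delta$ is
$F$-localized in $B(x,\rho)$, with $F$ independent of $r$. By \eqref{eq:dom},
\[
N(\psi)=\sum_x\langle\psi,A_x\psi\rangle
\le\sum_x\langle\psi,Z_x^\sharp\psi\rangle
\le C\,\delta\,\Psi(\rho)\,N(\psi).
\]
Here $\Psi(\rho)\le\exp(C\log^3r)$ for large $r$, while $\delta$ decays like a
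stretched exponential. We fix $r$ with $C\delta\Psi(\rho)<1$, and after that we
fix $\eps$. Then $N(\psi)=0$, which contradicts \eqref{eq:KN}. So the gap is at
least $2\gamma$.
\end{proof}

\begin{proposition}\label{prop:allR}
For $\eps$ as in Proposition~\ref{prop:key}, $\mathrm I(R)$ holds for every $R$.
\end{proposition}

\begin{proof}
Lemma~\ref{lem:frozen}(a) gives $\mathrm I(0)$. Assume $\mathrm I(R)$. By
Propositions~\ref{prop:key} and \ref{prop:small} there is $\kappa>0$,
independent of $R$, with the following property. For each $f'\in\cF_R$,
Proposition~\ref{prop:small} applied to $(P[f'],\w_{f'})$ covers all $P[f]$ with
$\|f-f'\|_\infty\le3\kappa$.

For $f\in\cF_{R+\kappa}$ put
\[
f^*:=\frac{R}{R+\kappa}\,f\in\cF_R,\qquad
\w_f:=\w_{f^*}\circ\alpha_{f^*,f}.
\]
On $\cF_R$ this agrees with the old definition, by (I2). Since
$\|f-f^*\|_\infty\le\kappa$, Proposition~\ref{prop:small} gives (I1).

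For (I2) we may subdivide the segment and assume
$\|f_0-f_1\|_\infty\le\kappa$. Then $f_0$, $f_1$ and $f_1^*$ lie within
$3\kappa$ of $f_0^*$. Consider the family of states that
Proposition~\ref{prop:small} provides around $f_0^*$. It is compatible with
transport along all segments in this neighbourhood. It therefore takes the
values $\w_{f_1^*}$, $\w_{f_0}$ and $\w_{f_1}$ at these three points, and (I2)
follows.

Finally let $f=z$ be constant. The generator of $\alpha_{z^*,z}$ has profile
$\kappa F$, so $\w_f(p_y(z))\le C\kappa$ for all $y$. If $C\kappa\le m_0$, then
Lemma~\ref{lem:frozen}(d) gives (I3). This proves $\mathrm I(R+\kappa)$.
\end{proof}

\subsection{Arbitrary Lipschitz functions}\label{sec:all}

We first replace $H[f]$ by $P[f]$. The regrouping used here is similar to the
decompositions of derivations in \cite{KSo}.

\begin{lemma}\label{lem:regroup}
If $f$ is $\eps$-Lipschitz, then $H[f]\simeq P[f]+V^f$ for a Hamiltonian $V^f$
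with profile $\eps F$. Its terms depend continuously on $f$, and $V^f=0$ for
constant $f$.
\end{lemma}

\begin{proof}
Order $\Z^d$ lexicographically and put
\[
\Delta_w:=\E_{\{y\succeq w\}}-\E_{\{y\succ w\}}
=\E_{\{y\succeq w\}}\bigl(1-\E_{\{w\}^c}\bigr).
\]
Let $O$ be $F$-localized at $y$. Then $\Delta_wO$ is $F(|y-w|)F$-localized at
$w$, with new profiles. Moreover, $O-\sum_w\Delta_wO$ is a scalar.

Let $d_y(z)=h_y(z)-p_y(z)$. By (A2), $\sum_y[d_y(z),u]=0$ for every
$u\in\A_{\{w\}}$. Averaging over the monomials at $w$ gives
$\sum_y\Delta_wd_y(z)=0$ for all $w$ and $z$. So we can take
\[
V^f_w:=\sum_y\Delta_w\bigl(d_y(f(y))-d_y(f(w))\bigr).
\]
The bound on its profile follows from (A1) and $|f(y)-f(w)|\le\eps|y-w|$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix a small $\eps_0$, and use the states of Proposition~\ref{prop:allR} for the
Lipschitz constant $\eps_0$. Let $f$ and $V$ be as in the theorem. Let $f^R$ be
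$f$ followed by the nearest-point projection onto the ball of radius $R$ in
$\R^k$. Then $f^R$ is $\eps$-Lipschitz, lies in $\cF_R$, and equals $f$ on any
given finite set once $R$ is large.

By Lemma~\ref{lem:growth}(c), $\alpha_{f^R(x),f^R}$ converges to an automorphism
$\alpha_x$. Hence
\[
\w_{f^R}\longrightarrow\w_f:=\w_{f(x)}\circ\alpha_x .
\]
The left side does not depend on $x$, so neither does $\w_f$.

Put $V'=V+V^f$, which has profile $\eps F$. Let $\alpha^R$ and $\alpha'$ be the
transports along $P[f^R]+sV'$ and $P[f]+sV'$. For small $\eps_0$,
Propositions~\ref{prop:key} and \ref{prop:small} show that
$\w_{f^R}\circ\alpha^R$ is a ground state of $P[f^R]+V'$ with gap $\gamma$.
These states converge to
\[
\w_{f,V}:=\w_f\circ\alpha' .
\]
Their derivations converge on $\A_0$ to that of $P[f]+V'\simeq H[f]+V$. So
\eqref{eq:gap} holds in the limit, which is (i).

For (ii) put $\beta_x=\alpha_x\circ\alpha'$ and apply
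Lemma~\ref{lem:growth}(a) and (b) to both factors.

For (iii) write $\w_{f,V}=\w_{f(0)}\circ\alpha_0\circ\alpha'$. The state $\w_z$
is continuous in $z$ by (I2). The terms of both generators depend continuously
on $(f,V)$. By Lemma~\ref{lem:growth}(c), so do the two automorphisms.
\end{proof}

\section{Proof of Theorem \ref{thm:mag}}\label{sec:mag}

For $z\in\R^d$, let $\Gamma_z$ be conjugation by the product of the on-site
unitaries $\e^{\ii(z\cdot w)q_w}$. Put
\[
h_y(z)=\Gamma_z(h_y),\qquad p_y(z)=\Gamma_z(p_y),\qquad
\w_z=\w\circ\Gamma_z^{-1}.
\]
Since $\Gamma_z$ preserves every $\A_X$, conditions (A2) and (A3) hold for all
$z$ with the same $C_0$. Charge conservation gives
\[
\partial_{z_j}h_y(z)=\ii\,\Gamma_z\Bigl(\sum_w(w_j-y_j)[q_w,h_y]\Bigr),
\]
and likewise for $p_y$. The right side is localized at $y$, uniformly in $y$ and
$z$. Hence the family is admissible, after enlarging $F_0$. We may also assume
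that $V$ has profile $F_0$.

Let $f(y)=\mathbf a(y)=\frac12by$, which is $C\|b\|$-Lipschitz. By charge
conservation, the constant $\mathbf a(y)\cdot y$ in \eqref{eq:peierls} has no
effect. Thus $h^b_y=h_y(f(y))$, and
\[
(H+\lambda V)^b=H[f]+\lambda V^b .
\]
The Hamiltonian $\lambda V^b$ has profile $|\lambda|F_0$, and its terms are
continuous in $(b,\lambda)$. Since $f(0)=0$, all claims follow from
Theorem~\ref{thm:main}. \qed

\appendix

\section{Basic notions on lattice systems}\label{app:basic}

\subsection{Dynamics and ground states}

Let $\E_X$ be the trace-preserving conditional expectation onto $\A_X$; see
\cite{AM} for fermions. It is a contraction, and $\E_X\E_Y=\E_{X\cap Y}$. A
\emph{monomial} is a finite product of on-site Weyl unitaries, or of Majorana
operators. For fermions we take operators of definite parity, and conjugations
and commutators are graded. For finite $X$, the map $\E_{X^c}$ is the average
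over conjugation by the monomials in $X$. Consequently
\begin{equation}\label{eq:twirl}
\|O-\E_YO\|\le\sup_{U\text{ in }Y^c}\|[U,O]\|,\qquad
\|O-\E_{X^c}O\|\le\sum_{w\in X}\ \sup_{u\text{ at }w}\|[u,O]\| ,
\end{equation}
where $U$ and $u$ are monomials.

Let $G(s)$ be Hamiltonians with a common profile and with terms that are
continuous in $s$. We use the following standard facts
\cite{NSY19,NSY18}. There is a cocycle of automorphisms with
$\partial_t\alpha_{s,t}=\alpha_{s,t}\circ\ii\Li_{G(t)}$ on localized operators.
For $|t-s|\le1$ it maps the unit ball of $\A_{\{x\}}$ to operators that are
$F$-localized at $x$, where $F$ depends only on $d$ and the profile of $G$. Two
such cocycles obey Duhamel's formula
\begin{equation}\label{eq:duh}
\alpha_{s,t}O-\alpha'_{s,t}O
=\ii\int_s^t\alpha_{s,u}\bigl(\Li_{G(u)}-\Li_{G'(u)}\bigr)\alpha'_{u,t}O\,\dd u .
\end{equation}
By dominated convergence, term-wise convergence of generators with a common
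profile implies pointwise convergence of the cocycles. For constant $G=H$ we
write $\tau_t$ for the dynamics.

The GNS Hamiltonian $K$ of a ground state satisfies $KA\Omega=(\Li_HA)\Omega$,
and $\A_0\Omega$ is a core for it. Condition \eqref{eq:gap} means
$K\ge\gamma(1-|\Omega\rangle\langle\Omega|)$. It is preserved when the states
converge weak$^*$ and the derivations converge on $\A_0$; compare
\cite[Lemma~3.1]{MMMTW}.

\subsection{Filters and parallel transport}

The following tools come from \cite{HW,Ki,BMNS}. Fix a real even function $w$
with $|w(t)|\le C\e^{-|t|^{1/2}}$ whose transform
$\widehat w(E)=\int w(t)\e^{\ii tE}\dd t$ equals $1$ for $|E|\le\gamma/2$ and
vanishes for $|E|\ge\gamma$. A suitable Gevrey cutoff function provides one. Put
\[
W(t):=\operatorname{sgn}(t)\int_{|t|}^\infty w(s)\,\dd s,\qquad
\widetilde O:=\int w(t)\,\tau_t(O)\,\dd t .
\]
By Lemma~\ref{lem:cone}, integrating $\tau_t(O)$ against $w$ or $W$ preserves
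localization at a site, with a new profile. We have
\begin{align}
\widetilde O-O&=\int W(t)\,\tau_t(\ii\Li_HO)\,\dd t,\label{eq:W}\\
(\widetilde h_y)_y&\simeq H,\label{eq:same}\\
\widetilde O\,\Omega&=\w(O)\,\Omega
\qquad\text{if $\w$ is a ground state with gap $\gamma$.}\label{eq:eig}
\end{align}
The first identity follows from $W'=\delta_0-w$. The second follows from
$\sum_y[\tau_th_y,A]=\tau_t\Li_H\tau_{-t}A=\Li_HA$. The third is the spectral
theorem.

A \emph{$C^1$ path} is a family $H(s)$, $s\in[0,1]$, whose terms are $C^1$ in
$s$, with a common profile for the terms and their derivatives. The
\emph{transport} along it is the automorphism $\alpha_{0,1}$ generated by
\[
G_y(s):=-\int W(t)\,\tau^s_t\bigl(\partial_sh_y(s)\bigr)\,\dd t ,
\]
where $\tau^s$ is the dynamics of $H(s)$. It is invariant under
reparametrization and multiplicative under concatenation. It depends
continuously on the path, for term-wise convergence with a common profile.

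Suppose only finitely many terms vary. Then $\alpha_{0,s}(A)=U_s^*AU_s$, where
$\partial_sU_s=-\ii\sum_yG_y(s)U_s$. Suppose also that the corresponding bounded
perturbations of $K$ keep a simple lowest eigenvalue with gap $\gamma$. Then
$U_s$ maps the initial lowest eigenvector to the one at time $s$
\cite[Proposition~2.4]{BMNS}.

\section{Some technical tools}\label{app:tools}

\subsection{A linear light cone}

Generators of parallel transport decay more slowly than exponentially. The
usual Lieb--Robinson bound then gives no finite velocity. Linear light cones for
slowly decaying interactions were obtained in \cite{CL,KSa}. For our class there
is a short direct proof. We write $X^r$ for the $r$-neighbourhood of $X$.

\begin{lemma}\label{lem:cone}
Let $G(s)$ have profile $F_1$. There are $v$ and $F$, depending only on $F_1$
and $d$, such that for all finite $X$, all $O\in\A_X$ and all $u\ge0$,
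\[
\dist\bigl(\alpha_{s,t}O,\ \A_{X^{v(1+|t-s|)+u}}\bigr)\le|X|\,\|O\|\,F(u).
\]
\end{lemma}

\begin{proof}
For integers $r\ge0$, let $c_k(r)$ be the supremum of
$\dist(\alpha_{s,t}O,\A_{B(x,r)})$ over all $x$, all $O\in\A_{\{x\}}$ with
$\|O\|\le1$, and all $|t-s|\le2^k$. Put $c_k(-1)=1$.

Let $\alpha=\alpha_{s,t}$ with $|t-s|\le2^k$, let $O\in\A_X$, and let $U$ be a
monomial outside $X^r$. By \eqref{eq:twirl},
\[
\|[\alpha O,U]\|\le2\|O\|\,\bigl\|(1-\E_{X^c})\alpha^{-1}U\bigr\|
\le2\|O\|\sum_{w\in X}\sup_{u\text{ at }w}\|[\alpha u,U]\|
\le4|X|\,\|O\|\,c_k(r).
\]
Using \eqref{eq:twirl} once more, we obtain
\begin{equation}\label{eq:multi}
\dist(\alpha O,\A_{X^r})\le4|X|\,\|O\|\,c_k(r).
\end{equation}

Now split a time interval of length at most $2^{k+1}$ in half. After the first
half, a single-site operator is a sum of pieces in $\A_{B(x,j)}$, $0\le j\le r$,
of norm at most $2c_k(j-1)$, and a remainder of norm at most $c_k(r)$. Applying
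\eqref{eq:multi} to each piece gives
\[
c_{k+1}(r)\le9(2r+1)^{d+1}\max_{\substack{i+j=r-1\\ i,j\ge-1}}c_k(i)\,c_k(j).
\]
We prove by induction that
\[
c_k(r)\le\exp\bigl(-b_k(r-R_k)_+^a\bigr),\qquad
b_k=1+\frac1{k+1},\qquad R_k\le v2^k .
\]
For $k=0$ this holds with some $a\in(0,1)$ and $R_0$, by the unit-time bound.
Given the claim for $k$, put $u=r-1-2R_k$. Since $t\mapsto t^a$ is subadditive,
for $u\ge0$ we get
\[
c_{k+1}(r)\le9\,(2u+4v2^k+3)^{d+1}\,\e^{-b_ku^a}.
\]
The prefactor is at most $\e^{(b_k-b_{k+1})u^a}$ as soon as
$u\ge D_k:=C(k+1+\log v)^{4/a}$. For smaller $u$ we use $c_{k+1}\le1$. So we can
take $R_{k+1}=2R_k+1+D_k$. Then
\[
2^{-k-1}R_{k+1}\le R_0+\sum_{j\ge0}2^{-j-1}(1+D_j)
\le R_0+C(1+\log v)^{4/a}\le v ,
\]
provided $v$ was chosen large. This closes the induction. The lemma follows from
\eqref{eq:multi}, after increasing $v$.
\end{proof}

\subsection{Linearly growing generators}

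The next lemma is close to the results of \cite{TWW}. We need it for stretched
exponential tails, with constants that are uniform in the position.

\begin{lemma}\label{lem:growth}
Fix a profile $F_1$ and a site $x$. Let $G(s)$, $s\in[0,1]$, be Hamiltonians
with some common profile, such that $G_w(s)$ is
$\eps(1+|w-x|)F_1$-localized at $w$. If $\eps$ is small, depending only on
$F_1$ and $d$, then the following holds for $\alpha=\alpha_{s,t}$,
$s,t\in[0,1]$. The constants do not depend on the common profile.
\begin{enumerate}
\item[(a)] If $O$ is $F$-localized in $B(y,\rho)$ and $|y-x|\le100\rho$, then
$\alpha O$ is $F'$-localized in $B(y,2\rho)$, with $F'$ independent of $\rho$.
\item[(b)] If $O$ is $F$-localized at $y$ and $|y-x|\le r$, then $\alpha O-O$ is
$\eps C_rF'$-localized at $y$.
\item[(c)] If a sequence of such generators converges term-wise for each $s$,
then the cocycles converge pointwise to automorphisms satisfying (a) and (b).
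These limits depend only on the limiting generator, and they depend on it
continuously.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Fix $u\ge0$ and put $m=1+\rho+u$ and $X=B(y,\rho+u/4)$. Replace $O$ by an
approximant $O'\in\A_X$, at the cost $F(u/4)$.

Let $\alpha'$ be generated by the terms with $|w-x|\le300m$. These have profile
$301\eps mF_1$. After rescaling time, Lemma~\ref{lem:cone} applies with
$|t-s|\le301\eps m$. Assume $301v\eps\le\frac14$. Then for all $u'\ge0$
\begin{equation}\label{eq:trunc}
\dist\bigl(\alpha'_{s,t}O',\ \A_{X^{v+m/4+u'}}\bigr)\le|X|\,F(u').
\end{equation}
The choice $u'=m/2-v-1$ shows that $\alpha'_{s,t}O'$ is within $F(m)$ of
$\A_{B(y,2\rho+u)}$. For $m\le2v+2$ this bound is trivial.

An omitted term sits at a distance $D>300m$ from $x$, while
$X\subseteq B(x,101m)$. By \eqref{eq:trunc} with $u'=D/4$, its commutator with
$\alpha'_{s,t}O'$ has norm at most $F(D)$. Summing these bounds in
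\eqref{eq:duh} gives $\|\alpha O'-\alpha'O'\|\le F(m)$.

(b) We have $\alpha_{s,t}O-O=\ii\int_s^t\alpha_{s,u}\Li_{G(u)}O\,\dd u$, and
$\Li_{G(u)}O$ is $\eps C_rF$-localized at $x$. Apply (a) with $y=x$ and
$\rho=0$.

(c) Let $G$ and $G'$ be two generators as in the lemma, and let $O$ be local. By
\eqref{eq:duh} and (a),
\[
\|\alpha O-\alpha'O\|\le\int_0^1\sum_w
\min\bigl\{2\|O\|\,\|G_w(u)-G'_w(u)\|,\ F(|w-x|)\bigr\}\,\dd u ,
\]
where $F$ depends on $O$. By dominated convergence, the cocycles and their
inverses converge pointwise. So the limits are automorphisms. The displayed
bound and the estimates (a) and (b) pass to the limit.
\end{proof}

\subsection{Examples of admissible systems}\label{app:ex}

In both examples we use that $O\le2EOE+2(1-E)$ for a projection $E$ and
$0\le O\le1$.

\paragraph{Frustration-free models.}
Let $h_y=p_y\ge0$ have finite range, and let $\w$ vanish on all $p_y$. Let $E$
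be the projection onto the kernel of $N_{x,r}$. Assume, uniformly in $x$ and
$r$, the local gap and LTQO conditions
\[
N_{x,r}\ge g(1-E),\qquad
\|EOE-\w(O)E\|\le F(r)\|O\|\quad\text{for }O\in\A_{B(x,r)} .
\]
Then $\w$ is the only zero-energy state, and hence pure. For $0\le O\le1$ in
$\A_{B(x,r)}$,
\[
O\le2\w(O)+2F(r)+2g^{-1}N_{x,r},
\]
which is (A3). For commuting projectors one can take $g=1$.

\paragraph{Free fermions.}
Let $\fh$ be a self-adjoint one-body operator with exponentially decaying kernel
and $|\fh|\ge g>0$. Let $\Pi_\pm$ be its spectral projections onto $\R_\pm$, and
let $\w$ be the quasi-free ground state. For a trace-class operator $T$ put
\[
\mathcal D(T):=\Pi_+T\Pi_++\Pi_-T\Pi_-,\qquad
M(T):=\dd\Gamma(\Pi_+T\Pi_+)+\tr(\Pi_-T)-\dd\Gamma(\Pi_-T\Pi_-).
\]
If $T\ge0$, then $0\le M(T)\le\tr T$ and $\w(M(T))=0$. Define
\[
p_y:=M\bigl(|\fh|^{1/2}1_{\{y\}}|\fh|^{1/2}\bigr).
\]
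By the Combes--Thomas estimate, $\Pi_\pm$, $\Pi_\pm|\fh|^{1/2}$ and
$\Pi_\pm|\fh|^{-1/2}$ have exponentially decaying kernels. So the $p_y$ are
localized, and they generate the same derivation as $\dd\Gamma(\fh)$. This is
(A2).

It suffices to check (A3) for large $r$. Let $\chi_r$ be the indicator function
of $B(x,r)$, put $\theta=\e^{-\sqrt r}$, and let $\Pi$ be the spectral
projection of $\mathcal D(\chi_r)$ for $(\theta,\infty)$. Since
$\chi_r\le2\mathcal D(\chi_r)$, we have $\|(1-\Pi)\chi_r\|\le\sqrt{2\theta}$.
Hence some unitary $\e^{\ii\kappa}$ with $\|\kappa\|_1\le Cr^d\sqrt\theta$ maps
$\ran\chi_r$ into $\ran\Pi$. Conjugation by $\e^{\ii\,\dd\Gamma(\kappa)}$ moves
$O\in\A_{B(x,r)}$, $0\le O\le1$, by at most $F(r)$. The result is an operator
$O'$ in the CAR algebra over $\ran\Pi$.

The projection $\Pi$ commutes with $\Pi_\pm$. So $\w$ is pure on this matrix
algebra, and its support projection $E$ satisfies $1-E\le M(\Pi)$. Therefore
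\[
O'\le2\w(O')+2M(\Pi).
\]
Finally, $\Pi=\mathcal D(\chi_r)Y$ with $\|Y\|\le1/\theta$. Hence
$J:=(1-\chi_{2r})|\fh|^{-1/2}\Pi$ has Hilbert--Schmidt norm at most
$C\e^{-cr}/\theta$. From
$\Pi=\Pi|\fh|^{-1/2}\chi_{2r}|\fh|^{1/2}+J^*|\fh|^{1/2}$ we get
\[
\Pi\le2g^{-1}|\fh|^{1/2}\chi_{2r}|\fh|^{1/2}+2|\fh|^{1/2}JJ^*|\fh|^{1/2}.
\]
Applying $M$ gives $M(\Pi)\le2g^{-1}N_{x,r}+F(r)$. This proves (A3) with
$C_0=\max\{2,4/g\}$.

\begin{thebibliography}{99}
\small
\bibitem{AM} H. Araki, H. Moriya, Equilibrium statistical mechanics of fermion
lattice systems, Rev. Math. Phys. 15 (2003), 93.
\bibitem{AS} J. Avron, B. Simon, Stability of gaps for periodic potentials
under variation of a magnetic field, J. Phys. A 18 (1985), 2199.
\bibitem{BDDF} S. Bachmann, W. De Roeck, B. Donvil, M. Fraas, Stability of
invertible, frustration-free ground states against large perturbations,
Quantum 6 (2022), 793.
\bibitem{BMNS} S. Bachmann, S. Michalakis, B. Nachtergaele, R. Sims,
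Automorphic equivalence within gapped phases of quantum lattice systems,
Commun. Math. Phys. 309 (2012), 835.
\bibitem{Be} J. Bellissard, Lipshitz continuity of gap boundaries for
Hofstadter-like spectra, Commun. Math. Phys. 160 (1994), 599.
\bibitem{BHM} S. Bravyi, M. B. Hastings, S. Michalakis, Topological quantum
order: stability under local perturbations, J. Math. Phys. 51 (2010), 093512.
\bibitem{CMS} \'A. Capel, T. M\"obus, K. Schmidt-Brauns, Local ground-state
stability under distant perturbations and weak errors in long-range quantum
systems, arXiv:2612.06286.
\bibitem{CL} C.-F. Chen, A. Lucas, Finite speed of quantum scrambling with long
range interactions, Phys. Rev. Lett. 123 (2019), 250605.
\bibitem{CGMT} H. D. Cornean, E. L. Giacomelli, D. Monaco, M. H. Thorn,
Universality of the Hall conductivity for a weakly interacting magnetic
fermionic gas in the Hartree--Fock approximation, arXiv:2602.15522.
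\bibitem{DS} W. De Roeck, M. Salmhofer, Persistence of exponential decay and
spectral gaps for interacting fermions, Commun. Math. Phys. 365 (2019), 773.
\bibitem{Ha} M. B. Hastings, The stability of free Fermi Hamiltonians,
J. Math. Phys. 60 (2019), 042201.
\bibitem{HW} M. B. Hastings, X.-G. Wen, Quasiadiabatic continuation of quantum
states, Phys. Rev. B 72 (2005), 045141.
\bibitem{KSo} A. Kapustin, N. Sopenko, Local Noether theorem for quantum
lattice systems and topological invariants of gapped states, J. Math. Phys. 63
(2022), 091903.
\bibitem{KSp} A. Kapustin, L. Spodyneiko, Higher-dimensional generalizations of
Berry curvature, Phys. Rev. B 101 (2020), 235130.
\bibitem{Ki} A. Kitaev, Anyons in an exactly solved model and beyond,
Ann. Phys. 321 (2006), 2.
\bibitem{Kn} S. Knabe, Energy gaps and elementary excitations for certain
VBS-quantum antiferromagnets, J. Stat. Phys. 52 (1988), 627.
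\bibitem{Ku} Y. Kubota, Stable homotopy theory of invertible gapped quantum
spin systems I: Kitaev's $\Omega$-spectrum, arXiv:2503.12618.
\bibitem{KSa} T. Kuwahara, K. Saito, Strictly linear light cones in long-range
interacting systems of arbitrary dimensions, Phys. Rev. X 10 (2020), 031010.
\bibitem{MMMTW} G. Marcelli, T. Miyao, D. Monaco, S. Teufel, M. Wesle, The
colored Hofstadter butterfly as a many-body quantum Hall phase diagram,
arXiv:2606.26256.
\bibitem{MZ} S. Michalakis, J. P. Zwolak, Stability of frustration-free
Hamiltonians, Commun. Math. Phys. 322 (2013), 277.
\bibitem{NSY18} B. Nachtergaele, R. Sims, A. Young, Lieb--Robinson bounds, the
spectral flow, and stability of the spectral gap for lattice fermion systems,
Contemp. Math. 717 (2018), 93.
\bibitem{NSY19} B. Nachtergaele, R. Sims, A. Young, Quasi-locality bounds for
quantum lattice systems I, J. Math. Phys. 60 (2019), 061101.
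\bibitem{NSY} B. Nachtergaele, R. Sims, A. Young, Stability of the bulk gap for
frustration-free topologically ordered quantum lattice systems,
arXiv:2102.07209.
\bibitem{Ne86} G. Nenciu, Stability of energy gaps under variations of the
magnetic field, Lett. Math. Phys. 11 (1986), 127.
\bibitem{Ne02} G. Nenciu, On asymptotic perturbation theory for quantum
mechanics: almost invariant subspaces and gauge invariant magnetic perturbation
theory, J. Math. Phys. 43 (2002), 1273.
\bibitem{TK} J. C. Y. Teo, C. L. Kane, Topological defects and gapless modes in
insulators and superconductors, Phys. Rev. B 82 (2010), 115120.
\bibitem{TWW} S. Teufel, M. Wesle, T. Wessel, Dynamics generated by spatially
growing derivations on quasi-local algebras, preprint.
\end{thebibliography}

\end{document}
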